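\documentclass{article}

\usepackage{geometry}
\usepackage{amsthm,amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\1{\mathbf{1}}
\def\B{\mathcal{B}}
\def\eps{\epsilon}
\def\taucov{\tau_{\text{cov}}}
\def\tcov{t_{\text{cov}}}
\def\thit{t_{\text{hit}}}

\begin{document}

\title{Deterministic approximation of cover times\\ to inverse polynomial accuracy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
  We give a deterministic algorithm that computes the expected cover
  time of any irreducible Markov chain on $n$ states, from any
  starting state, within a factor $1 \pm \eps$ in time
  quasi-polynomial in $n/\eps$. The distribution function of the cover
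  time can be computed to additive error $\eps$ in the same time. We
  assume neither reversibility, nor concentration, nor any bound on
  the hitting times. This answers the question of Aldous and Fill on
  derandomizing the cover time, up to a quasi-polynomial overhead.

  The proof builds the trajectory by repeated bisection of time. The
  random bits then split into polylogarithmically many layers, and as
  a function of any one layer, failure to cover is a DNF formula.
\end{abstract}

\section{Introduction}

Let $P$ be the transition matrix of an irreducible Markov chain
$\{X_t\}_{t \ge 0}$ on a set $V$ of $n$ states, started at $v_0 \in
V$. The main examples are simple random walks on connected graphs and
on strongly connected directed graphs. The \emph{cover time} $\taucov$
is the least $t$ for which $\{X_0, \ldots, X_t\} = V$.

On an undirected graph, simulating the walk estimates $\E_{v_0}
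\taucov$ within a factor $1 \pm \eps$ in time polynomial in
$n/\eps$. Aldous and Fill \cite{AF} asked whether the cover time can
also be computed efficiently without randomness. Feige and Zeitouni
\cite{FZ09} stated the question in the form of matching the accuracy
of simulation, and they settled it for trees.

Our main result attains this accuracy for every Markov chain, in
quasi-polynomial time. Throughout, matrices have rational entries,
$\eps \in (0, \frac{1}{16}]$ is rational, $\ell$ is the total bit
length of the input, and
\[ \psi(x) = (\log x)^4 \log\log x. \]

\begin{theorem} \label{thm:main}
  There are deterministic algorithms with running time
  \[ \ell^{O(1)} \cdot \exp\big( O(\psi(n/\eps)) \big) \]
  for the following two tasks. The input is an irreducible transition
  matrix $P$ on $n$ states, a state $v_0$, and $\eps$.
  \begin{enumerate}
  \item[(a)] Compute a number $\mu$ such that $|\mu - \E_{v_0}
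    \taucov| \le \eps \cdot \E_{v_0} \taucov$.
  \item[(b)] Given also an integer $t \ge 0$ written in binary,
    compute a number $p$ such that $|p - \P_{v_0}(\taucov \le t)| \le
    \eps$.
  \end{enumerate}
  All implied constants are universal.
\end{theorem}

\begin{remark}
  Trying every starting state approximates $\tcov = \max_v \E_v
  \taucov$. Part (a) also applies to the continuous time chain with
  unit exponential holding times, which has the same expected cover
  time.
\end{remark}

\begin{remark}
  The proof allows arbitrary subsets of $V$ as the targets to be
  visited (Theorem \ref{thm:sets}). This includes the edge cover time,
  for example.
\end{remark}

\begin{remark}
  The running time is not polynomial, and we leave open whether time
  polynomial in $n/\eps$ is possible. For arbitrary target sets, such
  an algorithm would also approximately count solutions of DNF
  formulas (Remark \ref{rmk:dnf}).
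\end{remark}

The most accurate earlier results for general graphs use the Gaussian
free field. Let $G = (V, E)$ be an undirected graph, let $M$ be the
expected maximum of the field on $G$, and let $\thit$ be the largest
expected hitting time. Ding, Lee, and Peres \cite{DLP12} proved that
$\tcov$ is within a constant factor of $|E| M^2$. Building on Ding
\cite{D14}, Zhai \cite{Z18} proved that
\[ \tcov = \left( 1 + O\big(\sqrt{\thit / \tcov}\big) \right) |E| M^2. \]
Meka \cite{M15} computes $M$ within a factor $1 \pm \eps$ in time
$n^{\widetilde{O}(1/\eps^2)}$. Together these give a polynomial time
approximation scheme for undirected graphs with $\thit \ll \tcov$.

For such graphs and fixed $\eps$, that scheme is faster than ours.
However, it needs reversibility, and its accuracy is limited by the
formula $|E|M^2$ itself. On the cycle, this formula is not
asymptotically exact. Even on the complete graph, it gives $n(\log n -
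\frac{1}{2} \log\log n + O(1))$, while $\tcov = n(\log n +
O(1))$. Theorem \ref{thm:main} has no such limit. Since $\tcov \le
n^3$ for connected simple graphs \cite{AKLLR79}, it yields the
following.

\begin{corollary} \label{cor:additive}
  Fix $a > 0$. The expected cover time of a connected simple graph on
  $n$ vertices, from any given vertex, can be computed
  deterministically to additive error $n^{-a}$ in time $n^{O(\log^3 n
    \log\log n)}$.
\end{corollary}

Some error must be allowed: Aghazadeh \cite{A26} recently showed that
achieving additive error $2^{-2n}$ is $\#\mathrm{P}$-hard.

The main step of the proof is Theorem \ref{thm:generator}, which says
that a polylogarithmic number of random bits suffices to simulate a
Markov chain, as far as covering is concerned. Standard generators for
space-bounded computation do not give this. They preserve the
probability of missing any one state, but testing whether \emph{some}
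state is missed takes $n$ bits of memory. We instead reduce the problem
to pseudorandom generators for DNF formulas.

Several ideas in the proof come from elsewhere. Filling in midpoints
is L\'evy's construction of Brownian motion, and it was used for local
access to random walks by Biswas, Pyne, and Rubinfeld
\cite{BPR22}. Replacing random bits by pseudorandom ones a group at a
time goes back to Ajtai and Wigderson \cite{AW89}; see also
\cite{LV96}. Local samplers have been composed with constant depth
circuits in learning theory \cite{FYYZ26}. Skipping uninformative
parts of a walk is familiar from spanning tree sampling
\cite{KM09}. The decomposition in Section \ref{subsec:mean} combines
the increments used by Matthews \cite{M88} with the importance
sampling of Karp, Luby, and Madras \cite{KLM89}. We have not found the
reduction of covering to DNF formulas in the literature.

\subsection{Related work on computing cover times}

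Expected hitting times solve linear equations. The bound $\thit \le
\tcov \le \thit(1 + \log n)$ of Matthews \cite{M88} therefore gives a
logarithmic approximation to $\tcov$ for every irreducible chain. For
undirected graphs, Kahn, Kim, Lov\'asz, and Vu \cite{KKLV00} improved
the factor to $O((\log\log n)^2)$, and \cite{DLP12} made it a
constant.

Less is known when the starting state is prescribed. For reversible
chains, Feige and Rabinovich \cite{FR03} obtained a polylogarithmic
factor. Chlamtac and Feige \cite{CF05} improved this by a reduction to
$\tcov$ that loses a factor $O(\log n)$.

Precise algorithms are available for special graphs, including trees
\cite{FZ09} and dense graphs \cite{CFP19}. In general, the cover time
can be computed exactly in exponential time by tracking the set of
visited states. We know of no earlier subexponential deterministic
algorithm achieving inverse polynomial error for all undirected
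graphs, or a factor $1 \pm \eps$ for all directed graphs.

\subsection{Outline}

Section \ref{sec:prelim} fixes notation and states the two external
theorems used in the proof. Section \ref{sec:generator} constructs the
generator for trajectories of polynomial length. Section
\ref{sec:long} removes the restriction on the length. Section
\ref{sec:cover} deduces Theorem \ref{thm:main}. Routine facts about
rounding and exact arithmetic are proved in the Appendix.

\section{Definitions and preliminaries} \label{sec:prelim}

We identify $V$ with $\{1, \ldots, n\}$. For $B \subset V$, let $T_B =
\inf\{ t \ge 0 : X_t \in B \}$, and write $T_y$ for $T_{\{y\}}$. We
will often use that $\psi(x^c) = O(\psi(x))$ for each fixed $c \ge 1$
and all $x \ge 16$.

\subsection{Killed chains}

A \emph{killed chain} is given by a nonnegative matrix $P$ on $V$ with
row sums at most $1$ and spectral radius less than $1$. From $x$, it
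moves to $y$ with probability $P(x, y)$. With the remaining
probability it moves to an absorbing state $\dagger \notin V$. Its
\emph{lifetime} $\zeta = \inf\{t : X_t = \dagger\}$ is almost surely
finite, and its \emph{range} is
\[ R = \{ X_0, \ldots, X_{\zeta - 1} \}. \]
We write $h(x, y) = \P_x(T_y < \infty)$.

\begin{lemma} \label{lem:linear}
  The following rational numbers can be computed exactly in time
  $\ell^{O(1)}$.
  \begin{enumerate}
  \item[(i)] For a killed chain, the probabilities $\P_x(T_B < \infty,
    \, X_{T_B} = y)$.
  \item[(ii)] For a transition matrix under which $B$ is reachable
    from every state, the expectations $\E_x T_B$.
  \end{enumerate}
  Moreover, $P^k$ can be computed exactly in time $(k\ell)^{O(1)}$.
\end{lemma}
\begin{proof}
  See Appendix.
\end{proof}

We also need to sample from a distribution using finitely many
bits. Let $\nu$ be a probability measure on $V$, and let $u \in \{0,
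1\}^b$, read as an integer in $\{0, \ldots, 2^b - 1\}$. Define
\[ \Phi(\nu, u) = \min \big\{ y \in V : \nu(\{1, \ldots, y\}) > u 2^{-b} \big\}. \]

\begin{lemma} \label{lem:round}
  The state $\Phi(\nu, u)$ always has positive $\nu$-measure. If $u$
  is uniform, the law of $\Phi(\nu, u)$ is within $n 2^{-b}$ of $\nu$
  in total variation.
\end{lemma}
\begin{proof}
  See Appendix.
\end{proof}

\subsection{Pseudorandom generators for DNF formulas}

A \emph{literal} is a Boolean variable or its negation. A \emph{term}
is a conjunction of literals, and a \emph{DNF formula} is a
disjunction of terms. The empty term is true and the empty disjunction
is false. We use the following theorem of De, Etesami, Trevisan, and
Tulsiani, which improves on work of Bazzi \cite{B09}.

\begin{theorem}[\cite{DETT10}] \label{thm:dnf}
  For every integer $K \ge 16$ there is a map $G_K : \{0,1\}^{s(K)}
  \to \{0,1\}^K$, computable in time $K^{O(1)}$, with $s(K) = O(\log^2
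  K \log\log K)$ and the following property. For every DNF formula $f$
  in $K$ variables with at most $K$ terms,
  \[ \big| \E f(G_K(\sigma)) - \E f(w) \big| \le \frac{1}{K}, \]
  where $\sigma \in \{0,1\}^{s(K)}$ and $w \in \{0,1\}^K$ are uniform.
\end{theorem}

\subsection{Times of first visits}

The following bound of Norris, Peres, and Zhai is needed only for part
(b) of Theorem \ref{thm:main}, and only when $t$ is very large.

\begin{theorem}[\cite{NPZ17}] \label{thm:surprise}
  In any Markov chain on $n$ states, $\P_x(T_y = t) \le n/t$ for all
  states $x, y$ and all integers $t \ge 1$.
\end{theorem}

\section{Simulating a Markov chain with few random bits} \label{sec:generator}

Say that a sequence $(y_0, \ldots, y_T)$ of states \emph{meets} a set
$B \subset \{0, \ldots, T\} \times V$ if $(s, y_s) \in B$ for some
$s$. In this section we prove the following theorem.

\begin{theorem} \label{thm:generator}
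  Let $P$ be any transition matrix on $n$ states, let $v_0 \in V$, and
  let $T, m \ge 1$ be integers. There is a map $\Gamma : \{0,1\}^r \to
  V^{T+1}$, computable in time $(\ell m T/\eps)^{O(1)}$, with
  \[ r = O\big( \psi(nmT/\eps) \big) \]
  and the following property. For all $B_1, \ldots, B_m \subset \{0,
  \ldots, T\} \times V$ and uniform $\sigma \in \{0,1\}^r$,
  \[ \Big| \P\big( \Gamma(\sigma) \text{ meets every } B_i \big) - \P_{v_0}\big( (X_0, \ldots, X_T) \text{ meets every } B_i \big) \Big| \le \eps. \]
\end{theorem}

Here is the idea. The chain fails to meet every $B_i$ when there
\emph{exists} $i$ such that \emph{for all} $s$ we have $(s, X_s)
\notin B_i$. This has the shape of a DNF formula. But if the chain is
run forward in time, each $X_s$ depends on all earlier random bits, so
the event need not be a small DNF formula in those bits.

We therefore sample $X_T$ first, then $X_{T/2}$, then $X_{T/4}$ and
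$X_{3T/4}$, and so on. Now $X_s$ depends on at most one random choice
at each scale. We divide the bits into layers according to their scale
and their position within a choice. Once all layers but one are fixed,
$X_s$ depends on a single bit, and the event really is a DNF formula
with at most $m$ terms. Theorem \ref{thm:dnf} then lets us replace the
layers one at a time.

Extending the trajectory if necessary, we assume that $T = 2^L$. We
set
\[ b = \lceil \log_2 (2nT/\eps) \rceil. \]

\subsection{A dyadic construction of the trajectory}

For $1 \le t \le T$, define the \emph{scale} $g(t)$ to be the largest
power of $2$ dividing $t$. For an integer $g \ge 1$ and states $x, z$
with $P^{2g}(x, z) > 0$, define the midpoint distribution
\[ \nu^g_{x, z}(y) = \frac{P^g(x, y) P^g(y, z)}{P^{2g}(x, z)}. \]

Given strings $u_1, \ldots, u_T \in \{0,1\}^b$, we define a sequence
$Y = Y(u) \in V^{T+1}$. Start with
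\[ Y_0 = v_0, \qquad Y_T = \Phi\big( P^T(v_0, \cdot), u_T \big). \]
Treat the other times in order of decreasing scale, breaking ties from
left to right. For $1 \le t < T$ with $g(t) = g$, set
\begin{equation} \label{eq:midpoint}
  Y_t = \Phi\big( \nu^g_{Y_{t-g}, Y_{t+g}}, u_t \big).
\end{equation}
The times $t \pm g$ are multiples of $2g$ in $[0, T]$, so they have
already been treated. We also need $P^{2g}(Y_{t-g}, Y_{t+g}) > 0$,
which follows by induction on the scale. Indeed, Lemma \ref{lem:round}
gives $P^T(Y_0, Y_T) > 0$, and it shows that \eqref{eq:midpoint}
produces a state with $P^g(Y_{t-g}, Y_t) > 0$ and $P^g(Y_t, Y_{t+g}) >
0$.

\begin{lemma} \label{lem:law}
  If $u_1, \ldots, u_T$ are independent and uniform, then the law of
  $Y(u)$ is within $\eps/2$ in total variation of the law of $(X_0,
  \ldots, X_T)$ under $\P_{v_0}$.
\end{lemma}
\begin{proof}
  Reveal the values of $X$ in the order used to construct $Y$. When a
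  time $t < T$ of scale $g$ is reached, $X_{t-g}$ and $X_{t+g}$ are
  known, and no value strictly between these times is known. By the
  Markov property, the conditional law of $X_t$ given all revealed
  values is $\nu^g_{X_{t-g}, X_{t+g}}$.

  We couple $X$ and $Y$ one time after another. If they agree so far,
  Lemma \ref{lem:round} lets us make them agree at the next time
  except with probability $n 2^{-b}$. The same holds for the first
  step, at time $T$. The total probability of disagreement is at most
  $Tn2^{-b} \le \eps/2$.
\end{proof}

\begin{lemma} \label{lem:local}
  For $1 \le s \le T$, the state $Y_s$ is a function of the strings
  $u_t$ with $t$ in the set
  \[ A(s) = \{ 1 \le t \le T : g(t) \ge g(s) \text{ and } |s - t| < g(t) \}. \]
  This set contains at most one time of each scale.
\end{lemma}
\begin{proof}
  We use induction in order of decreasing scale. The state $Y_T$
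  depends only on $u_T$, and $T \in A(T)$. Now let $s < T$ and $g =
  g(s)$. By \eqref{eq:midpoint}, $Y_s$ is a function of $u_s$,
  $Y_{s-g}$, and $Y_{s+g}$. Since $s \in A(s)$ and $Y_0$ is constant,
  it suffices to prove that $A(s') \subset A(s)$ for each nonzero $s'
  \in \{s - g, s + g\}$.

  Let $t \in A(s')$. Then $g(t) \ge g(s') \ge 2g$, so both $s' - t$
  and $g(t)$ are multiples of $2g$. The strict inequality $|s' - t| <
  g(t)$ therefore gives $|s' - t| \le g(t) - 2g$. Hence $|s - t| \le
  g(t) - g$, and $t \in A(s)$.

  Finally, distinct times of the same scale $g'$ are at least $2g'$
  apart, so at most one of them is at distance less than $g'$ from
  $s$.
\end{proof}

\subsection{Layers}

For $g \in \{1, 2, 4, \ldots, T\}$ and $1 \le k \le b$, the
\emph{layer} $(g, k)$ consists of the $k$th bits of the strings $u_t$
with $g(t) = g$. This partitions the bits of $u$ into
\[ D = (L + 1) b \]
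layers, each containing at most $T$ bits. Given $B_1, \ldots, B_m$,
let $f(u)$ be the indicator that $Y(u)$ fails to meet at least one of
the $B_i$.

\begin{lemma} \label{lem:layer}
  Fix arbitrary values for all bits outside one layer. As a function
  of the bits in that layer, $f$ is a DNF formula with at most $m$
  terms.
\end{lemma}
\begin{proof}
  Let the layer be $(g, k)$. By Lemma \ref{lem:local}, each $Y_s$
  depends on at most one string $u_t$ with $g(t) = g$. Only one bit of
  that string belongs to the layer. Thus $Y_s$ is a function of at
  most one unfixed bit, and each condition $(s, Y_s) \notin B_i$ is
  either constant or equivalent to a literal. We have
  \[ f = \bigvee_{i = 1}^m \; \bigwedge_{s = 0}^T \1_{\{ (s, Y_s) \notin B_i \}}. \]
  Remove the conditions that are identically true, and then remove the
  conjunctions that are identically false. What remains is a DNF
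  formula with at most $m$ terms.
\end{proof}

The formula in Lemma \ref{lem:layer} depends on the fixed bits. This
causes no difficulty, because the generator of Theorem \ref{thm:dnf}
works for all such formulas at once.

\subsection{Proof of Theorem \ref{thm:generator}}

\begin{proof}[Proof of Theorem \ref{thm:generator}]
  Let $K = \max\{ T, m, \lceil 2D/\eps \rceil \}$, and number the
  layers $1, \ldots, D$ in any order. For $\sigma = (\sigma_1, \ldots,
  \sigma_D)$ with $\sigma_j \in \{0,1\}^{s(K)}$, fill layer $j$ with
  the initial bits of $G_K(\sigma_j)$. Call the resulting array
  $u(\sigma)$, and define $\Gamma(\sigma) = Y(u(\sigma))$.

  Both $L + 1$ and $b$ are $O(\log(nmT/\eps))$, and $K =
  (nmT/\eps)^{O(1)}$. The seed length is therefore
  \[ r = D \cdot s(K) = O\big( \psi(nmT/\eps) \big). \]
  By Lemma \ref{lem:linear} and Theorem \ref{thm:dnf}, $\Gamma$ can be
  evaluated in the stated time.

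  For $0 \le j \le D$, let $u^{(j)}$ be a random array with
  independent layers. Its first $j$ layers are filled by $G_K$ from
  uniform seeds, and its other layers are uniform. Then $u^{(0)}$ is
  uniform, and $u^{(D)}$ has the law of $u(\sigma)$.

  For $j \ge 1$, the arrays $u^{(j-1)}$ and $u^{(j)}$ have the same
  law outside layer $j$. In both, layer $j$ is independent of the
  rest. Conditioning on the rest and applying Lemma \ref{lem:layer}
  and Theorem \ref{thm:dnf}, we get
  \[ \big| \E f(u^{(j)}) - \E f(u^{(j-1)}) \big| \le \frac{1}{K}. \]
  Summing over $j$ gives $|\E f(u(\sigma)) - \E f(u^{(0)})| \le D/K
  \le \eps/2$. By Lemma \ref{lem:law}, $\E f(u^{(0)})$ is within
  $\eps/2$ of the probability that $(X_0, \ldots, X_T)$ fails to meet
  some $B_i$. Taking complements finishes the proof.
\end{proof}

\begin{remark}
  With all layers but one fixed, every indicator $\1_{\{Y_s = x\}}$ is
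  a constant or a literal. The argument therefore applies to any class
  of Boolean functions closed under such substitutions, for instance
  constant depth circuits. A generator for that class on independent
  bits gives a generator for the same class on Markov trajectories,
  with a seed $D$ times as long.
\end{remark}

\section{Chains with long lifetimes} \label{sec:long}

The seed length in Theorem \ref{thm:generator} depends on $T$, and the
cover time of a directed graph can be exponential in $n$. The next
theorem removes this dependence.

\begin{theorem} \label{thm:killed}
  Given a killed chain on $n$ states, a state $v_0$, and sets $B_1,
  \ldots, B_m \subset V$, the probability
  \[ \P_{v_0}\big( R \cap B_i \ne \emptyset \text{ for all } i \big) \]
  can be computed deterministically to additive error $\eps$ in time
  $\ell^{O(1)} \exp( O(\psi(nm/\eps)) )$.
\end{theorem}

A killed chain can make very many jumps between two states only if
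each is almost certain to be reached from the other. In that case,
with high probability, it visits both states or neither. So we may keep
just one of them.

\subsection{A set of representatives}

Fix $\delta \in (0, 1)$. Call states $x$ and $y$ \emph{close} if $h(x,
y) \ge 1 - \delta$ and $h(y, x) \ge 1 - \delta$. Starting from $S =
\{v_0\}$, go through the other states in turn, adding each one to $S$
unless it is close to a state already in $S$.

For $x \in S$ put $\rho(x) = x$. For $x \notin S$, let $\rho(x)$ be a
state of $S$ close to $x$. Since distinct states of $S$ are not close,
\begin{equation} \label{eq:separated}
  h(x, y) h(y, x) \le 1 - \delta \qquad \text{for all distinct } x, y \in S.
\end{equation}

\begin{lemma} \label{lem:represent}
  With $\P_{v_0}$-probability at least $1 - 2n\delta$, every $x \in V$
  satisfies $\1_{\{x \in R\}} = \1_{\{\rho(x) \in R\}}$.
\end{lemma}
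\begin{proof}
  The strong Markov property at $T_x$ gives
  \[ \P_{v_0}\big( x \in R, \; \rho(x) \notin R \big) \le 1 - h(x, \rho(x)) \le \delta. \]
  The same bound holds with $x$ and $\rho(x)$ exchanged. Now sum over
  $x$.
\end{proof}

\subsection{The chain observed on the representatives}

Let $Z$ record the visits of $X$ to $S$, omitting consecutive
repetitions. Formally, set $\theta_0 = 0$ and
\[ \theta_{k+1} = \inf \big\{ t > \theta_k : X_t \in S \setminus \{ X_{\theta_k} \} \big\}, \]
with $\theta_{k+1} = \infty$ if $\theta_k = \infty$. Put $Z_k =
X_{\theta_k}$ when $\theta_k$ is finite, and $Z_k = \dagger$ otherwise.

By the strong Markov property, $Z$ is a Markov chain on $S \cup
\{\dagger\}$, with $\dagger$ absorbing. For distinct $x, y \in S$, its
transition probability from $x$ to $y$ is
\[ \P_x\big( T_{S \setminus \{x\}} < \infty, \; X_{T_{S \setminus \{x\}}} = y \big). \]
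The set of states of $S$ visited by $Z$ is exactly $R \cap S$.

\begin{lemma} \label{lem:short}
  For every integer $T \ge 1$, we have $\P_{v_0}(Z_T \ne \dagger) \le
  n^2/(\delta T)$.
\end{lemma}
\begin{proof}
  For distinct $x, y \in S$, let $N_{xy}$ count the transitions of $Z$
  from $x$ to $y$. When such a transition is completed, $X$ is at
  $y$. To complete another, it must visit $x$ and afterwards visit
  $y$. By the strong Markov property and \eqref{eq:separated}, this
  has conditional probability at most $1 - \delta$. Hence
  $\P_{v_0}(N_{xy} \ge j) \le (1 - \delta)^{j-1}$ for $j \ge 1$, and
  $\E_{v_0} N_{xy} \le 1/\delta$.

  If $Z_T \ne \dagger$, then $\sum_{x \ne y} N_{xy} \ge T$. The lemma
  follows from Markov's inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:killed}]
  Take $\delta = \eps/(6n)$ and $T = \lceil 18 n^3/\eps^2 \rceil$. By
  Lemma \ref{lem:linear}, we can compute $S$, $\rho$, and the
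  transition matrix of $Z$ in time $\ell^{O(1)}$.

  By Lemmas \ref{lem:represent} and \ref{lem:short}, with probability
  at least $1 - 2\eps/3$ the event in Lemma \ref{lem:represent} holds
  and $Z_T = \dagger$. In that case, for every $i$,
  \[ R \cap B_i \ne \emptyset \quad \Longleftrightarrow \quad R \cap \rho(B_i) \ne \emptyset \quad \Longleftrightarrow \quad \{Z_0, \ldots, Z_T\} \cap \rho(B_i) \ne \emptyset. \]

  Apply Theorem \ref{thm:generator} to $Z$, with error $\eps/3$ and
  the sets $\{0, \ldots, T\} \times \rho(B_i)$. Enumerate all seeds,
  and output the fraction whose trajectory meets all these sets. The
  total error is at most $\eps$. Since $Z$ has at most $n + 1$ states
  and $T = (n/\eps)^{O(1)}$, the number of seeds is $\exp(
  O(\psi(nm/\eps)) )$. Each takes time $(\ell m/\eps)^{O(1)}$.
\end{proof}

\section{Application to cover times} \label{sec:cover}

For a family $\B = (B_1, \ldots, B_m)$ of subsets of $V$, define
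\[ \tau_\B = \max_{1 \le i \le m} T_{B_i}. \]
Theorem \ref{thm:main} is the case of the following theorem in which
$\B$ consists of the $n$ singletons.

\begin{theorem} \label{thm:sets}
  Given a transition matrix $P$ on $n$ states, a state $v_0$, and a
  family $\B$ of $m$ sets, the following can be computed
  deterministically in time $\ell^{O(1)} \exp( O(\psi(nm/\eps)) )$.
  \begin{enumerate}
  \item[(a)] The mean $\E_{v_0} \tau_\B$ to relative error $\eps$,
    provided that each $B_i$ is reachable from every state.
  \item[(b)] The probability $\P_{v_0}(\tau_\B \le t)$ to additive
    error $\eps$, for any integer $t \ge 0$ given in binary.
  \end{enumerate}
\end{theorem}

\subsection{The mean} \label{subsec:mean}

For a general chain and starting state, most of $\E_{v_0} \tau_\B$ can
come from events of exponentially small probability. Additive
estimates of the distribution function are then of no help. We instead
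express the mean through covering probabilities of other chains.

For $1 \le j \le m$, let $H_j(x) = \E_x T_{B_j}$ and $W_j = V
\setminus B_j$. For $x \in W_j$, we have $H_j(x) \ge 1$ and
\[ H_j(x) = 1 + \sum_{z \in W_j} P(x, z) H_j(z). \]
It follows that the Doob transform
\[ P_j(x, z) = \frac{P(x, z) H_j(z)}{H_j(x)}, \qquad x, z \in W_j, \]
has row sums $1 - 1/H_j(x) < 1$. Thus it defines a killed chain on
$W_j$. Let $J = \{ j : v_0 \notin B_j \}$. For $j \in J$, let $p_j$ be
the probability that this killed chain, started at $v_0$, visits $B_i
\cap W_j$ for every $i < j$.

\begin{lemma} \label{lem:mean}
  We have $\displaystyle \E_{v_0} \tau_\B = \sum_{j \in J} H_j(v_0) \, p_j$.
\end{lemma}
\begin{proof}
  Let $C_0 = 0$ and $C_j = \max_{i \le j} T_{B_i}$. Then
  \[ C_j - C_{j-1} = \#\{ t \ge 0 : C_{j-1} \le t < T_{B_j} \}, \]
  which vanishes if $j \notin J$. For $j \in J$, taking expectations
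  gives
  \begin{equation} \label{eq:paths}
    \E_{v_0} (C_j - C_{j-1}) = \sum_{(x_0, \ldots, x_t)} \; \prod_{s = 0}^{t-1} P(x_s, x_{s+1}).
  \end{equation}
  The sum is over all finite sequences in $W_j$, of any length, that
  start at $v_0$ and visit $B_i$ for every $i < j$.

  The probability that the chain $P_j$ follows such a sequence and is
  then killed at the next step is
  \[ \left( \prod_{s = 0}^{t-1} \frac{P(x_s, x_{s+1}) H_j(x_{s+1})}{H_j(x_s)} \right) \frac{1}{H_j(x_t)} = \frac{1}{H_j(v_0)} \prod_{s = 0}^{t-1} P(x_s, x_{s+1}). \]
  These events are disjoint, and their probabilities add up to
  $p_j$. So the right side of \eqref{eq:paths} equals $H_j(v_0)
  p_j$. Summing over $j$ proves the lemma, since $C_m = \tau_\B$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sets}(a)]
  Compute the functions $H_j$ and the matrices $P_j$ exactly, using
  Lemma \ref{lem:linear}. If $1 \in J$, set $\hat{p}_1 = p_1 = 1$. For
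  every other $j \in J$, use Theorem \ref{thm:killed} to compute
  $\hat{p}_j$ with $|\hat{p}_j - p_j| \le \eps/m$. Output $\mu =
  \sum_{j \in J} H_j(v_0) \hat{p}_j$.

  Since $T_{B_j} \le \tau_\B$, each $H_j(v_0)$ is at most $\E_{v_0}
  \tau_\B$. Lemma \ref{lem:mean} now gives
  \[ \big| \mu - \E_{v_0} \tau_\B \big| \le \frac{\eps}{m} \sum_{j \in J} H_j(v_0) \le \eps \cdot \E_{v_0} \tau_\B. \]
  We made at most $m$ calls to Theorem \ref{thm:killed}, each on an
  input of length $\ell^{O(1)}$. As $\psi(nm^2/\eps) =
  O(\psi(nm/\eps))$, the running time is as claimed.
\end{proof}

\subsection{The distribution function}

Write $F(s) = \P_{v_0}(\tau_\B \le s)$. For large $t$, we will replace
$t$ by a random time concentrated near it. The next lemma bounds the
resulting error.

\begin{lemma} \label{lem:lipschitz}
  For all integers $s \ge 0$ and $t \ge 1$,
  \[ |F(s) - F(t)| \le \frac{2n^2 |s - t|}{t}. \]
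\end{lemma}
\begin{proof}
  If $s < t/2$, the right side exceeds $1$, so assume $s \ge t/2$. If
  $\tau_\B = k \ge 1$, then some state is visited for the first time
  at time $k$. Theorem \ref{thm:surprise} thus gives $\P_{v_0}(\tau_\B
  = k) \le n^2/k$. The quantity $|F(s) - F(t)|$ is a sum of $|s - t|$
  such probabilities, all with $k \ge t/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sets}(b)]
  Let $N = \lceil 64 n^4/\eps^2 \rceil$. If $t < N$, apply Theorem
  \ref{thm:generator} with $T = N$ and the sets $\{0, \ldots, t\}
  \times B_i$, and enumerate the seeds.

  Suppose now that $t \ge N$, and put $q = N/t$. Alongside $X$, run an
  independent counter that starts at $1$ and increases by $1$ with
  probability $q$ at each step. Kill the pair when the counter reaches
  $N + 1$. This is a killed chain on $V \times \{1, \ldots, N\}$.

  Its lifetime $\zeta$ is independent of $X$ and is a sum of $N$
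  independent geometric variables with mean $1/q$. Hence $\E \zeta =
  t$ and $\operatorname{Var} \zeta \le t^2/N$. Its range intersects
  every set $B_i \times \{1, \ldots, N\}$ exactly when $\tau_\B \le
  \zeta - 1$, an event of probability $\E F(\zeta - 1)$. By Lemma
  \ref{lem:lipschitz},
  \[ \big| \E F(\zeta - 1) - F(t) \big| \le \frac{2n^2}{t} \big( \E |\zeta - t| + 1 \big) \le 2n^2 \left( \frac{1}{\sqrt{N}} + \frac{1}{t} \right) \le \frac{4n^2}{\sqrt{N}} \le \frac{\eps}{2}. \]

  We compute $\E F(\zeta - 1)$ to additive error $\eps/2$ using
  Theorem \ref{thm:killed}. The killed chain has $nN =
  (n/\eps)^{O(1)}$ states and a description of length $(\ell
  N)^{O(1)}$, so the running time is as claimed.
\end{proof}

\begin{remark}
  Theorem \ref{thm:killed} also gives the law of the last visited
  state of an irreducible chain. For $y \ne v_0$, the state $y$ is
  visited last exactly when the chain killed on hitting $y$ has range
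  $V \setminus \{y\}$.
\end{remark}

\begin{remark} \label{rmk:dnf}
  Theorem \ref{thm:sets}(b) contains approximate counting for DNF
  formulas. Given a formula in $k$ variables, let $X_s = (s, w_s)$ for
  $1 \le s \le k$, where the $w_s$ are independent uniform bits. Let
  $B_i$ consist of the pairs $(s, a)$ for which $w_s = a$ falsifies
  the $i$th term. Then $\tau_\B \le k$ exactly when $w$ falsifies the
  formula. A running time polynomial in $\ell/\eps$ would therefore
  give a deterministic polynomial time algorithm for this counting
  problem with inverse polynomial error. We know of no published
  algorithm of that kind; see \cite{LV96, DETT10, GMR13}. This
  reduction does not apply to singleton targets.
\end{remark}

\section{Appendix}

\subsection{Proof of Lemma \ref{lem:linear}}

\begin{proof}
  For $x \in B$, the quantities in (i) and (ii) are trivial. Let $Q$
  be the restriction of $P$ to $V \setminus B$. In both cases $Q$ has
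  spectral radius less than $1$, so $I - Q$ is invertible. As vectors
  indexed by $x \in V \setminus B$, the two quantities are
  \[ (I - Q)^{-1} P(\cdot, y) \quad (y \in B) \qquad \text{and} \qquad (I - Q)^{-1} \1. \]
  Rational linear systems can be solved exactly in polynomial time
  \cite{E67}.

  Finally, the entries of $P$ have a common denominator $d$ with
  $O(\ell)$ bits. The entries of $(dP)^k$ are integers between $0$ and
  $d^k$, so $k$ matrix multiplications compute $P^k$ in time
  $(k\ell)^{O(1)}$.
\end{proof}

\subsection{Proof of Lemma \ref{lem:round}}

\begin{proof}
  We have $\Phi(\nu, u) = y$ exactly when $u2^{-b}$ lies in the
  interval
  \[ \big[ \nu(\{1, \ldots, y-1\}), \; \nu(\{1, \ldots, y\}) \big), \]
  which has length $\nu(y)$. If $\nu(y) = 0$, the interval is
  empty. In general, the number of multiples of $2^{-b}$ in it differs
  from $2^b \nu(y)$ by at most $1$. So the probability of each $y$ is
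  within $2^{-b}$ of $\nu(y)$, and we sum over $y$.
\end{proof}

\end{document}
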